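\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\dist}{dist}

\title[The singular set up to codimension three]{Smoothness of the singular set in the obstacle problem up to codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For the classical obstacle problem in $\R^n$, $n\ge3$, we show that outside a set of dimension $n-3$ every singular point agrees, to infinite order, with one of Sakai's planar singularities spread along a manifold. In particular, the singular points at which the solution is not a square to infinite order are covered by countably many $C^\infty$ manifolds of dimension $n-2$, up to a set of dimension $n-3$. For $n=3$ this answers a question of Franceschini and Serra. We also prove that each lower stratum $\Sigma_m$ is covered by $C^\infty$ manifolds of dimension $m$, up to a set of dimension $m-1$.
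\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The obstacle problem}
Let $n\ge3$ and let $\Omega\subset\R^n$ be open. By a \emph{solution} we mean a function $u\in C^{1,1}_{\rm loc}(\Omega)$ with
\begin{equation}\label{eq:obst}
\Delta u=\chi_{\{u>0\}},\qquad u\ge0 .
\end{equation}
The set $\{u=0\}$ is its \emph{contact set}. By \cite{C77,C98,KN}, the free boundary $\de\{u>0\}$ is an analytic hypersurface outside a relatively closed \emph{singular set} $\Sigma$. At each $x\in\Sigma$,
\begin{equation}\label{eq:caff}
u(x+y)=p_x(y)+o(|y|^2),
\end{equation}
where $p_x\ge0$ is a quadratic form with $\Delta p_x=1$. The remainder is uniform for $x$ in compact subsets of $\Sigma$, and $x\mapsto p_x$ is continuous. The stratum
\[
\Sigma_m:=\{x\in\Sigma:\dim\ker p_x=m\},\qquad 0\le m\le n-1,
\]
is locally contained in a $C^1$ manifold of dimension $m$ \cite{C98}.

\subsection{The link with the thin obstacle problem}
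Call \emph{square} an analytic solution whose contact set is an analytic hypersurface, such as $x_n^2/2$. The \emph{order} $\lambda(x)$ of $x\in\Sigma_{n-1}$ is the supremum of the numbers $\mu$ such that $u(y)-P(y)=O(|y-x|^\mu)$ for some square $P$ defined near $x$. Figalli and Serra \cite{FS} proved that $\lambda(x)>2$. We set
\[
\Sigma^\infty:=\{x\in\Sigma_{n-1}:\lambda(x)=\infty\}.
\]
Franceschini and Zato\'n \cite{FZ} showed that $\Sigma^\infty$ is locally contained in a $C^\infty$ hypersurface, and that $\dim_\HH(\Sigma\setminus\Sigma^\infty)\le n-2$. When $\lambda(x)$ is finite, the leading term of $u-P$ is a homogeneous solution of the thin obstacle problem. This is one of the motivations of the work of Franceschini and Serra \cite{FrS} on that problem.

\subsection{The question of regularity in codimension two}
The set $\Sigma\setminus\Sigma^\infty$ contains the singularities one actually expects to meet: cusps of the contact set, tangencies between its components, and the places where a component is born. In the plane, Sakai \cite{Sa1,Sa2} proved by complex analysis that these are the only ones. In higher dimensions they occur along sets of dimension $n-2$, which \cite{FZ} treats as exceptional.

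Is this part of the singular set smooth too? Franceschini and Serra ask, as the second open question in the introduction of \cite{FrS}, whether in $\R^3$ the singular set of every solution lies on countably many $C^\infty$ curves and surfaces, apart from a set of dimension zero. We prove this and its analogue in every dimension, and we identify the singularities.

\subsection{Main results}
Write $x=(x',x_n)$. Let $\gamma,B$ be real analytic near $0\in\R^{n-1}$, with $\gamma(0)=B(0)=0$ and $\nabla B(0)\ne0$, and put
\[
M:=\{x_n=\gamma(x'),\ B(x')=0\}.
\]
Up to a rigid motion, a \emph{Sakai solution with edge $M$} is a solution $v$, defined near $0$, of one of the following kinds.
\begin{enumerate}
\item[(i)] \emph{Contact along $M$}, for $\lambda\in\{2,4,\dots\}$. The function $v$ is analytic, its contact set is $M$, and $v=B^\lambda$, $\de_nv=0$ on the graph of $\gamma$.
\item[(ii)] \emph{Two tangent sheets}, for $\lambda\in\{3,5,\dots\}$. The contact set is $\{|x_n-\gamma|\le B^{\lambda-1}\}$.
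\item[(iii)] \emph{Cusp}, for $\lambda\in\{\frac72,\frac{11}2,\dots\}$. The contact set is $\{B\le0,\ |x_n-\gamma|\le|B|^{\lambda-1}\}$.
\end{enumerate}
In each case $v$ is determined by $\gamma$ and $B$ through a Cauchy problem.

\begin{theorem}\label{thm:main}
Let $u$ solve \eqref{eq:obst}. There is $S\subset\Sigma$ with $\dim_\HH S\le n-3$ such that the following holds.
\begin{itemize}
\item $\Sigma\setminus(\Sigma^\infty\cup S)$ is covered by countably many $C^\infty$ manifolds of dimension $n-2$.
\item For each $x\in\Sigma\setminus(\Sigma^\infty\cup S)$ and each $N$, there is a Sakai solution $v$, whose edge passes through $x$, such that
\begin{equation}\label{eq:expansion}
u(y)=v(y)+O(|y-x|^N)\qquad\text{as }y\to x.
\end{equation}
\end{itemize}
\end{theorem}

The exponent of $v$ is $\lambda=\lambda(x)$ if $x\in\Sigma_{n-1}$, and $\lambda=2$ if $x\in\Sigma_{n-2}$. The bound $n-3$ is optimal, since \eqref{eq:expansion} fails on the whole kernel of a quadratic solution of rank three.

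\begin{corollary}\label{cor:3d}
Let $n=3$. After removing a set of Hausdorff dimension zero, $\Sigma$ is covered by countably many $C^\infty$ curves and surfaces. The surfaces are needed only for $\Sigma^\infty$.
\end{corollary}

The same method applies to every lower stratum.

\begin{theorem}\label{thm:lower}
Let $u$ solve \eqref{eq:obst} and let $1\le m\le n-2$. Outside a set of dimension at most $m-1$, the stratum $\Sigma_m$ is covered by countably many $C^\infty$ manifolds of dimension $m$. At each remaining point $x$, and for each $N$, \eqref{eq:expansion} holds with an analytic solution $v$ whose contact set is an analytic $m$-manifold through $x$.
\end{theorem}

\subsection{A survey of previous results}
\begin{itemize}
\item \emph{Lower strata.} The $C^1$ covering of \cite{C98} was improved to $C^{1,\log}$ in \cite{CSV}. Up to a set of dimension $m-1$, \cite{FS} covers $\Sigma_m$ by manifolds with two derivatives.
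\item \emph{Top stratum.} Expansions outside a set of dimension $n-2$ were obtained to order three in \cite{FS}, to any order below five in \cite{FRS1}, and to all orders in \cite{FZ}. They stop at the points of finite order, which are the subject of Theorem \ref{thm:main}.
\item \emph{Points of finite order.} At order three, the blow-up is unique \cite{FRS1}. In his recent proof of generic regularity in $\R^5$, Kim \cite{Kim} studies the orders $3$ and $7/2$. For the latter he uses neighbouring singular points to improve the approximation by a slit. To our knowledge, no expansion of arbitrary order was available at such points for $n\ge3$.
\item \emph{The thin obstacle problem.} In \cite{FrS} the solution is expanded one order beyond its blow-up outside a set of dimension $n-3$, which gives a $C^{1,1}$ covering. See also \cite{SY} for the frequency $7/2$.
\end{itemize}

\subsection{Open questions}
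Our theorems are covering results, and we treat only a constant right-hand side. We do not prove that $\Sigma$ is itself a manifold near the points where \eqref{eq:expansion} holds. Nor do we decide whether $S$ can be taken countable when $n=3$.

\section{Explanation of the proofs and organization of the paper}

We measure, at every scale, the distance from $u$ to the whole family of Sakai solutions. These are exact solutions, so their difference with $u$ obeys good elliptic estimates. Let $E$ be the set of points of a given finite order $\lambda$. Fix $s>n-3$, and call a scale \emph{rich} if $E$ has definite $s$-dimensional Hausdorff content at that scale. The proof has two steps.

\smallskip\noindent\textbf{Step 1.} At a rich scale the distance improves by an \emph{arbitrarily small} factor. The normalized difference between $u$ and a Sakai solution converges to a solution of a linear problem. This limit has finitely many angular modes that would unfold the singularity. Their coefficients are analytic along the edge and vanish on the limit of $E$, so they vanish identically. Every other mode is tangent to the family, and can be subtracted.

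\smallskip\noindent\textbf{Step 2.} Outside a set of dimension close to $s$, a positive proportion of the scales is rich. The other scales cost only a fixed factor, so the distance decays faster than every power. Whitney's theorem then gives the covering. All orders are reached at once, and no monotonicity formula beyond the order $\lambda$ is used.

\smallskip
The alternation between scales where the singular set is spread out and scales where it is thin comes from \cite{FRS2,FrS}, where the gain is a small power. Recentring the comparison at nearby singular points goes back to Simon \cite{Si}, and Lemma \ref{lem:nearby} is modelled on its use in \cite{FrS}. Section \ref{sec:blowups} reproves, in the form we need, results that are essentially in \cite{FS,FRS1,FZ}. The new ingredients are the family of exact models with its tangent space (Section \ref{sec:models}) and the unlimited gain at rich scales (Section \ref{sec:decay}).

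Section \ref{sec:prelim} contains preliminaries. The lower strata are treated in Section \ref{sec:lower}, and the main results are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $x'=(x'',x_{n-1})$, $\Pi:=\{x_n=0\}$ and $L:=\{x_{n-1}=x_n=0\}$. Even and odd refer to $x_n$, and $\N=\{0,1,\dots\}$. We set
\[
u_{y,r}:=r^{-2}u(y+r\,\cdot),\qquad \|w\|_{y,r}:=\|w\|_{L^2(B_r(y))},\qquad\|w\|_r:=\|w\|_{0,r}.
\]
A function $w$ \emph{vanishes to order $\mu$} at $y$ if $\|w\|_{y,r}=O(r^{\mu+n/2})$ as $r\to0$.

Constants may depend on $n$, on the order under consideration, and on a fixed compact subset of $\Sigma$. The small constant $\kappa_0$ is decreased finitely many times. In compactness arguments we pass to subsequences without comment.

\subsection{Elliptic estimates}
If $u,v$ are solutions and $w=u-v$, then $\Delta w=\chi_{\{u>0\}}-\chi_{\{v>0\}}$. Hence $w\Delta w\ge0$ and $\Delta|w|\ge|\Delta w|$. Therefore, for $r<R$,
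\begin{equation}\label{eq:elliptic}
\|w\|_{L^\infty(B_r)}+\|\nabla w\|_{L^2(B_r)}+\|\Delta w\|_{L^1(B_r)}\le C_{r,R}\|w\|_R .
\end{equation}

\subsection{The Cauchy problem}
Let $\BB\subset\mathbb C^{n-1}$ be the ball of a large fixed radius $R_0$. Our \emph{data} are holomorphic functions on $\BB$ that are real on real points, with norm $|\gamma|_*:=\sup_\BB(|\gamma|+|\nabla\gamma|)$. For $|\gamma|_*\le\kappa_0$ and $|f|_*<\infty$, let $P_{\gamma,f}$ solve
\[
\Delta P=1,\qquad P=f(x')\ \text{ and }\ \de_nP=0\quad\text{on }\{x_n=\gamma(x')\}.
\]
By the linear Cauchy--Kovalevskaya theorem, if $R_0$ is large then $P_{\gamma,f}$ exists on $Q:=\{|x'|\le2,\ |x_n|\le2\}$. It depends analytically on $(\gamma,f)$, with values in $C^2(Q)$.

Suppose that $P_{0,f}=p$ is a diagonal quadratic form. Then the differential at $(0,f)$ sends $(\dot\gamma,\dot f)$ to the harmonic function $w$ with
\begin{equation}\label{eq:differential}
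w=\dot f,\qquad \de_nw=-(\de_{nn}p)\,\dot\gamma\qquad\text{on }\Pi .
\end{equation}

We put $P_\gamma:=P_{\gamma,0}$. Then $P_0=x_n^2/2$ and $\de_{nn}P_\gamma\ge\frac12$, so $P_\gamma$ is a square. Locally, every square has this form. We write $w[\dot\gamma]$ for the odd harmonic function with $\de_nw=-\dot\gamma$ on $\Pi$.

Rescaling gives the following. If the graphs of $\gamma,\tilde\gamma$ pass through $y$ and $\gamma-\tilde\gamma$ vanishes to order $k\in\N$ at $y'$, then $P_\gamma-P_{\tilde\gamma}$ vanishes to order $k+1$ at $y$. If $y=0$, both graphs are tangent to $\Pi$ there, and $\pi$ is the leading term of $\gamma-\tilde\gamma$, then $w[\pi]$ is the leading term of $P_\gamma-P_{\tilde\gamma}$.

\subsection{The thin obstacle problem}
A \emph{Signorini solution} is a function $q\in H^1_{\rm loc}$ such that $\Delta q\le0$ is supported in $\Pi$, $q\ge0$ on $\Pi$, and $q\Delta q=0$. Its odd part is harmonic. Almgren's frequency centred on $\Pi$ is nondecreasing, and it is constant only for homogeneous solutions \cite{ACS}. We use three standard consequences, for solutions in $\R^n$.
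\begin{itemize}
\item[(S1)] If $\|q\|_R\le CR^{\lambda+n/2}$ for all $R>0$, then $q$ is $\lambda$-homogeneous.
\item[(S2)] If $q$ is $\lambda$-homogeneous and vanishes at $y\in\Pi$ to every order below $\lambda$, then $q$ is invariant in the direction $y$.
\item[(S3)] Let $q\ne0$ be even, $\lambda$-homogeneous with $\lambda>2$, and invariant in $n-2$ independent directions of $\Pi$. Then
\[
\lambda\in\II:=\{3,4,5,\dots\}\cup\{\tfrac72,\tfrac{11}2,\dots\}.
\]
After an orthogonal change of $x'$, $q$ is a positive multiple of
\[
\psi_\lambda:=\begin{cases}-\lambda^{-1}\operatorname{Im}(x_{n-1}+i|x_n|)^\lambda&\lambda\text{ odd},\\ \phantom{-}\lambda^{-1}\operatorname{Re}(x_{n-1}+i|x_n|)^\lambda&\text{otherwise}.\end{cases}
\]
\end{itemize}

\begin{lemma}\label{lem:signorini}
Let $u_j$ be solutions, $|\gamma_j|_*\to0$ and $\tau_j\to0$. If $w_j:=(u_j-P_{\gamma_j})/\tau_j$ is bounded in $L^2(B_1)$, then it subconverges in $L^2_{\rm loc}(B_1)$ to a Signorini solution.
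\end{lemma}
\begin{proof}
By \eqref{eq:elliptic}, $w_j\to q$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. We have $\Delta w_j\le0$, with equality on compact sets off $\Pi$ for large $j$. Also $w_j\ge0$ on the graph of $\gamma_j$. So $\Delta q\le0$ is supported in $\Pi$, and $q\ge0$ there. Finally, $w_j\Delta w_j\ge0$ and lower semicontinuity give $\int\nabla q\cdot\nabla(\varphi q)\le0$ for test functions $\varphi\ge0$. Hence $q\Delta q=0$.
\end{proof}

\subsection{Two geometric lemmas}
Let $E\subset\R^n$ be bounded and $0<s<n$. A dyadic number $r=2^{-\ell}$ is a \emph{rich scale} for $x\in E$ if
\[
\HH^s_\infty(E\cap B_{r/2}(x))\ge c_0r^s,
\]
where $c_0=c_0(n)$ is small. Hausdorff content is upper semicontinuous under Hausdorff convergence of compact sets. So any limit of rescalings of $E\cap B_{r/2}(x)$ along rich scales has positive $\HH^s$ measure. The next lemma is related to \cite[Lemma 12.6]{FRS2}.

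\begin{lemma}\label{lem:rich}
For $s'>s$ there is $\vartheta>0$ such that $\HH^{s'}$-almost every $x\in E$ has the following property, for some $\ell_0=\ell_0(x)$:
\begin{equation}\label{eq:rich}
\text{for all $\ell\ge\ell_0$, at least $\vartheta\ell$ of the scales $2^{-1},\dots,2^{-\ell+1}$ are rich for $x$.}
\end{equation}
\end{lemma}
\begin{proof}
For a dyadic cube $T$ of side $d(T)\le1$, let $h(T)$ be the infimum of $\sum d(T_i)^s$ over the covers of $E\cap T$ by dyadic subcubes of $T$. Call $T$ \emph{full} if $h(T)=d(T)^s$.

The sum of $h$ over the children of $T$ equals $h(T)$ if $T$ is not full, and is at most $2^nh(T)$ in any case. Let $k(T)$ be the number of full strict ancestors of $T$. By induction on $\ell$,
\[
\sum_{d(T)=2^{-\ell}}2^{-nk(T)}h(T)\le C .
\]
Let $Z_\ell$ be the set of points of $E$ whose cube of side $2^{-\ell}$ has $k(T)\le\ell(s'-s)/(2n)$. Then
\[
\HH^{s'}_\infty(Z_\ell)\le C2^{-\ell(s'-s)}2^{\ell(s'-s)/2},
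\]
so $\limsup Z_\ell$ is $\HH^{s'}$-null. If $x$ lies in a full cube $T$, then a fixed dyadic multiple of $d(T)$ is a rich scale for $x$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:whitney}
Let $F\subset\R^n$ be bounded. Suppose that for $x\in F$ and dyadic $r\le r_0$ we are given $M_{x,r}\ni x$ such that $r^{-1}(M_{x,r}-x)$ is, in some orthonormal frame, a graph over the unit ball of $\R^m$, with slope at most $1/10$ and with uniform bounds in every $C^k$. Suppose that, for every $N$,
\begin{equation}\label{eq:compatible}
\dist(z,M_{x,r})\le C_Nr^N
\end{equation}
whenever $y\in F\cap B_{r/16}(x)$, $r'\in\{r,r/2\}$ and $z\in M_{y,r'}\cap B_{r/8}(x)$. Then $F$ is covered by finitely many $C^\infty$ manifolds of dimension $m$.
\end{lemma}
\begin{proof}
By interpolation, $M_{y,r'}$ and $M_{x,r}$ are $O(r^N)$-close in every $C^k$ inside $B_{r/20}(y)$. So the tangent plane of $M_{x,r}$ at $x$ converges uniformly as $r\to0$, and the limit is uniformly continuous in $x$. Split $F$ into finitely many small pieces and decrease $r_0$. We may then assume that each $M_{x,r}$ is the graph of a map $f_{x,r}$ over a common $m$-plane. Let $\bar x$ be the projection of $x$ to that plane.

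Summing over dyadic scales gives two facts. First, each $D^kf_{x,r}$ is bounded on $B_{r/50}(\bar x)$, uniformly in $x$ and $r$. Second, $D^kf_{x,r}(\bar x)=J_k(x)+O(r^N)$ for a limit $J_k(x)$ and every $N$.

Given $x\ne y$ in $F$, choose $r$ with $r/200<|x-y|\le r/100$. Then $|\bar x-\bar y|\ge|x-y|/2$ and $D^kf_{x,r}(\bar y)=J_k(y)+O(r^N)$. Taylor's formula for $f_{x,r}$ now shows that the jets $(J_k)$ satisfy Whitney's conditions of every order, uniformly. The extension theorem \cite{W} gives a $C^\infty$ map whose graph contains $F$.
\end{proof}

\section{Blow-ups in the top stratum are two-dimensional up to dimension reduction}\label{sec:blowups}

\subsection{Frequency relative to a square}

\begin{lemma}\label{lem:freq}
Let $u$ be a solution in $B_1$, let $|\gamma|_*\le\kappa_0$, and let $y\in B_{1/2}$ lie on the graph of $\gamma$. Suppose that $w:=u-P_\gamma=o(|x-y|^2)$, and that $w\not\equiv0$ near $y$. Then there is $\lambda\in[2,\infty)$, the order of $w$ at $y$, such that:
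\begin{itemize}
\item[(a)] $\|w\|_{y,Rr}/\|w\|_{y,r}\to R^{\lambda+n/2}$ as $r\to0$, for every $R>0$;
\item[(b)] $\|w\|_{y,r}\le C_\mu r^{\mu+n/2}\|w\|_1$ for $r\le\frac12$ and $2\le\mu\le\lambda$.
\end{itemize}
The convergence in (a) is uniform on compact families of functions $\gamma$ with the same $y$ and the same $\lambda$.
\end{lemma}
\begin{proof}
Move $y$ to $0$ and rotate so that the graph $\Gamma$ is tangent to $\Pi$. Let $d$ be the signed distance to $\Gamma$. Let $\bar x$ be the horizontal part of the point of $\Gamma$ nearest to $x$, and put $\rho:=(|\bar x|^2+d^2)^{1/2}$. Then $\rho^2=|x|^2+O(|x|^3)$ is smooth, and $\rho\nabla\rho\cdot\nabla d=d$.

The field $X:=\rho\nabla\rho/|\nabla\rho|^2$ satisfies $DX={\rm Id}+O(\rho)$. Since $P_\gamma/d^2$ is smooth and positive, $X\cdot\nabla P_\gamma=(2+O(\rho))P_\gamma$. Now $\Delta w=-\chi_{\{u=0\}}$, and $w=-P_\gamma$, $\nabla w=-\nabla P_\gamma$ on $\{u=0\}$. Therefore
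\begin{equation}\label{eq:Xw}
(X\cdot\nabla w)\Delta w=(2+O(\rho))\,w\Delta w .
\end{equation}
For small $r$ define
\[
H:=\int_{\{\rho=r\}}w^2|\nabla\rho|,\qquad D:=\int_{\{\rho<r\}}|\nabla w|^2,\qquad I:=\int_{\{\rho<r\}}w\Delta w\ge0 .
\]
Since $w^2$ is subharmonic, $H>0$. Put $\phi:=rD/H$ and $J:=rI/H$.

The divergence theorem gives $\int_{\{\rho=r\}}w\,\de_\nu w=D+I$ and
\begin{equation}\label{eq:Hprime}
rH'/H=n-1+2(\phi+J)+O(r).
\end{equation}
Rellich's identity for $X$ and \eqref{eq:Xw} give
\[
rD'=(n-2+O(r))D+2r\int_{\{\rho=r\}}\frac{(\de_\nu w)^2}{|\nabla\rho|}-(4+O(r))I .
\]
The last integral is at least $(D+I)^2/H$. Hence
\begin{equation}\label{eq:phiprime}
r\phi'\ge2J(\phi+J-2)-Cr(\phi+J).
\end{equation}

Let $h:=r^{-n-3}H$ and $W:=h(\phi-2)$. Both tend to $0$ as $r\to0$. By \eqref{eq:Hprime} and \eqref{eq:phiprime},
\[
rW'\ge h\big[2(\phi+J-2)^2-Cr(\phi+J+1)\big]\ge-Crh,\qquad rh'\ge2W-Crh.
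\]
With $\bar h(r):=\max_{(0,r]}h$, this gives $W\ge-Cr\bar h$ and then $h'\ge-C\bar h$. So $\bar h\le2h$ for $r$ below a dimensional constant, and $\phi\ge2-Cr$. Inserting this in \eqref{eq:phiprime} yields
\[
(e^{Cr}\phi)'\ge J^2/r .
\]

Thus $\lambda:=\phi(0+)\ge2$ exists, $\phi\ge\lambda e^{-Cr}$, and $\int_0^rJ^2\,dt/t\to0$ as $r\to0$. Integrating \eqref{eq:Hprime} gives (a) and (b). On a compact family with constant $\lambda$, the monotone convergence $e^{Cr}\phi\downarrow\lambda$ is uniform by Dini's theorem. Hence so is (a).
\end{proof}

\subsection{The order of a point}
At $x\in\Sigma_{n-1}$ we always use coordinates in which $p_x=y_n^2/2$. In the definition of $\lambda(x)$ it suffices to use the squares $P_\gamma$ with $\gamma$ a polynomial and $\gamma(0)=0$, $\nabla\gamma(0)=0$.

Suppose that two of these give different orders. The smaller one is then the order of the difference of the two squares, so it is an integer. Consequently, a finite $\lambda(x)$ is attained.

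Fix a compact set $\KK\subset\Sigma_{n-1}$.

\begin{lemma}\label{lem:jets}
For $\mu>2$ there is $C$ with the following property. For each $x\in\KK$ with $\lambda(x)\ge\mu$ there is a polynomial $\gamma_x$, of degree less than $\mu-1$ and with coefficients bounded by $C$, such that
\[
|u(x+y)-P_{\gamma_x}(y)|\le C|y|^\mu\qquad\text{for }|y|\le1/C.
\]
\end{lemma}
\begin{proof}
There is exactly one polynomial of degree less than $\mu-1$ that gives order at least $\mu$. It is obtained by truncation. By Lemma \ref{lem:freq}(b) and \eqref{eq:elliptic}, it suffices to bound its coefficients.

For $\mu\le3$ it is zero. If $k<\mu\le k+1$ with $k\ge3$, it equals $\tilde\gamma+\pi$, where $\tilde\gamma$ is the polynomial for the exponent $k$ and $\pi$ is homogeneous of degree $k-1$. Then
\[
w[\pi](y)=\lim_{r\to0}r^{-k}\big(u(x+ry)-P_{\tilde\gamma}(ry)\big),
\]
which is bounded by induction.
\end{proof}

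We say that $y\in B_{1/2}$ is a \emph{$(\mu,\kappa)$-point} of a solution $u$ if it lies on the graph of some $\gamma$ with $|\gamma|_*\le\kappa$ such that $u-P_\gamma$ vanishes to order $\mu$ at $y$. Lemma \ref{lem:jets} and the continuity of $p_x$ give the following.
\begin{itemize}
\item[$(*)$] Given $\mu>2$ and $\kappa>0$, let $r$ be small enough, uniformly in $x\in\KK$. Then each $z\in\KK\cap B_{r/2}(x)$ with $\lambda(z)\ge\mu$ rescales to a $(\mu,\kappa)$-point of $u_{x,r}$.
\end{itemize}

\subsection{Blow-ups}

\begin{proposition}\label{prop:blowup}
Let $\lambda:=\lambda(x)<\infty$. For small $r$ there are polynomials $\gamma^r$, with $\gamma^r(0)=0$ and $|\gamma^r|_*\to0$, such that $u_{x,r}-P_{\gamma^r}$ vanishes to order $\lambda$ at $0$ and
\[
r^{\lambda-1}\le\tau_r:=\|u_{x,r}-P_{\gamma^r}\|_1\to0 .
\]
Along any sequence $r\to0$, the functions $(u_{x,r}-P_{\gamma^r})/\tau_r$ subconverge in $L^2(B_1)$ to a nonzero, even, $\lambda$-homogeneous Signorini solution.
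\end{proposition}
\begin{proof}
Take $x=0$ and let $\gamma$ attain $\lambda$. If $\lambda\notin\N$, let $\gamma^r$ be the rescaling of $\gamma$. Lemma \ref{lem:freq}(a) gives the bounds on $\tau_r$. Together with Lemma \ref{lem:signorini} and (S1), it also shows that the limits are nonzero $\lambda$-homogeneous solutions. Their odd part is harmonic, so it vanishes.

If $\lambda\in\N$, consider the compact family $\gamma+\pi$, where $\pi$ is homogeneous of degree $\lambda-1$ and $|\pi|_*\le A$. All its members give the order $\lambda$. Let $\pi_r$ minimize $\|u-P_{\gamma+\pi}\|_r$, and let $\gamma^r$ be the rescaling of $\gamma+\pi_r$. By the uniformity in Lemma \ref{lem:freq}, only evenness remains to be proved.

We have $\|u-P_\gamma\|_r\le Cr^{\lambda+n/2}$ and $r^{-\lambda}(P_{\gamma+\pi}-P_\gamma)(r\,\cdot)\to w[\pi]$. So for $A$ large and $r$ small the minimum is interior. The first variation then shows that each limit is orthogonal to the odd harmonic polynomials of degree $\lambda$. Hence it is even.
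\end{proof}

\begin{lemma}\label{lem:spine}
Let $|\gamma_j|_*\to0$, $\tau_j\to0$ and $(u_j-P_{\gamma_j})/\tau_j\to q$ in $L^2(B_1)$, with $q$ even. Let $y_j\to y$ be $(\mu,o(1))$-points of $u_j$, with $\mu>2$ and corresponding functions $\tilde\gamma_j$. Let $\pi_j$ consist of the Taylor terms of $\tilde\gamma_j-\gamma_j$ at $y_j'$ of degree less than $\mu-1$. Then $|\pi_j|_*=o(\tau_j)$, and $q$ vanishes to order $\mu$ at $y$.
\end{lemma}
\begin{proof}
Note that $|\pi_j|_*\to0$ and $y\in\Pi$, and that $u_j-P_{\gamma_j+\pi_j}$ vanishes to order $\mu$ at $y_j$. Divide this function by $\tau_j+|\pi_j|_*$. The limit is $\alpha q-w[\pi]$, with $\alpha+|\pi|_*=1$. By Lemma \ref{lem:freq}(b), it vanishes to order $\mu$ at $y$, and so do its even and odd parts. Since $w[\pi]$ is a polynomial of degree less than $\mu$, we get $\pi=0$ and $\alpha=1$.
\end{proof}

\subsection{Dimension reduction}

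\begin{corollary}\label{cor:other}
The set $\{x\in\Sigma_{n-1}:\lambda(x)\notin\II\cup\{\infty\}\}$ has dimension at most $n-3$.
\end{corollary}
\begin{proof}
We use \cite[Proposition 7.3]{FRS1}, which reads as follows. Let $f\colon E\to\R$. Suppose that for each $x\in E$ and $\eps>0$ there is $\varrho>0$ such that, for all $r<\varrho$, the set $\{y\in E\cap B_r(x):|f(y)-f(x)|\le\varrho\}$ lies within $\eps r$ of an $m$-plane through $x$. Then $\dim_\HH E\le m$.

Let $E$ be the part of our set in $\KK$, and take $f=\lambda$ and $m=n-3$. If the hypothesis fails at $x$, there are $r_j\to0$ and $n-2$ sequences of points of $\KK\cap B_{r_j/2}(x)$ whose orders tend to $\lambda(x)$ and whose rescalings have linearly independent limits. By $(*)$, Lemma \ref{lem:spine} and (S2), the blow-up of Proposition \ref{prop:blowup} is invariant in these directions. Then (S3) gives $\lambda(x)\in\II$, a contradiction.
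\end{proof}

\section{Sakai solutions and their linearization}\label{sec:models}

In this section and the next, $\lambda\in\II$ is fixed, $\psi:=\psi_\lambda$ and $h(t):=(-t)^{\lambda-1}$.

\subsection{The models}
A triple $(\gamma,B,\tau)$ is \emph{$\kappa$-flat} if
\[
|\gamma|_*+|B-x_{n-1}|_*\le\kappa,\qquad0\le\tau\le\kappa .
\]
Its \emph{edge} is $M:=\{x_n=\gamma,\ B=0\}$. When $\lambda$ is not even, put
\[
K:=\{|x_n-\gamma|\le\tau h(B)\},
\]
with the restriction $B\le0$ if $\lambda$ is a half-integer.

\begin{lemma}\label{lem:models}
For $R_0$ large, each $\kappa_0$-flat triple determines a solution $v=v[\gamma,B,\tau]$ in $Q$, equal to $P_\gamma$ when $\tau=0$, with the following properties.
\begin{itemize}
\item[(a)] If $\lambda$ is even, then $v=P_{\gamma,\tau B^\lambda/\lambda}$. Otherwise, for $\tau>0$, the contact set of $v$ is $K$.
\item[(b)] $v\ge c\tau B^\lambda$ if $\lambda$ is even, and $v\ge c\tau (B_+)^\lambda$ if $\lambda$ is a half-integer.
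\item[(c)] $|v[\tilde\gamma,\tilde B,\tilde\tau]-v[\gamma,B,\tau]|\le C\big(|\tilde\gamma-\gamma|_*+\tau|\tilde B-B|_*+|\tilde\tau-\tau|\big)$.
\end{itemize}
\end{lemma}
\begin{proof}
For even $\lambda$ everything follows from Section \ref{sec:prelim}, since $\de_{nn}v\ge\frac12$. For odd $\lambda$, let $v$ be $P_{\gamma+\tau h(B)}$ above $K$, $P_{\gamma-\tau h(B)}$ below $K$, and $0$ on $K$.

Let $\lambda$ be a half-integer. By scaling, it suffices to work in a small fixed neighbourhood of $0$. Here $o(1)$ denotes quantities that tend to $0$ with $\kappa_0$.

\emph{A square root chart.} Parametrize $M$ by $s=x''\mapsto X(s)$. Along $M$, let $\nu_2$ be the upward unit normal of the graph of $\gamma$. Let $\nu_1$ be the unit normal to $M$ that is tangent to this graph and points into $\{B>0\}$. Write
\[
x=X(s)+z_1\nu_1+z_2\nu_2,\qquad z=z_1+iz_2 .
\]
The Euclidean metric becomes $G_{ab}\,ds^ads^b+|dz+iz\,A_a\,ds^a|^2$, with real analytic $G_{ab}$ and $A_a$. So $\Delta$ is the sum of $\Delta_z$, of first order terms in $z$, and of a second order operator in the fields $\de_{s^a}$ and $z_1\de_{z_2}-z_2\de_{z_1}$.

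Put $z=\zeta^2$, with $\zeta=\xi_1+i\xi_2$. The fields $|\zeta|^2\de_{z_i}$ have coefficients linear in $\zeta$. Hence
\begin{equation}\label{eq:grushin}
4|\zeta|^2\Delta=\Delta_\zeta+\mathcal T,
\end{equation}
where $\mathcal T$ has analytic coefficients. The second order part of $\mathcal T$ vanishes on $\{\zeta=0\}$, and $\mathcal T$ does not lower the order of vanishing along $\{\zeta=0\}$.

\emph{Lifting the cusp.} The surface $\de K$ is parametrized by
\[
x''=s,\qquad B=-t^2,\qquad x_n=\gamma+\tau t^{2\lambda-2}.
\]
Along it, $-z/t^2$ is analytic in $(s,t)$ and close to $1$. So $\zeta=it(-z/t^2)^{1/2}$ lifts $\de K$ to an analytic hypersurface $\widetilde S=\{\xi_1=g(s,\xi_2)\}$.

For $\tau=0$ the parametrization is even in $t$, so the corresponding function $g_0$ is odd in $\xi_2$. The parameter $\tau$ moves $z$ by $i\tau t^{2\lambda-2}(1+o(1))$. Therefore
\[
g=g_0+\tfrac12\tau\,\xi_2^{2\lambda-3}(1+o(1)),
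\]
and the exponent $2\lambda-3$ is even. It follows that at most one of $\pm\zeta$ lies in $\{\xi_1>g\}$. Neither does exactly when $-g(s,-\xi_2)\le\xi_1\le g(s,\xi_2)$, and this region projects onto $K$. Thus $\{\xi_1>g\}$ projects bijectively onto the complement of $K$.

\emph{The solution.} The surface $\widetilde S$ is noncharacteristic for \eqref{eq:grushin}. Let $\tilde v(s,\zeta)$ solve $(\Delta_\zeta+\mathcal T)\tilde v=4|\zeta|^2$, with $\tilde v=|\nabla\tilde v|=0$ on $\widetilde S$. For $\tau=0$ it is the lift of $P_\gamma$. Hence
\[
\tilde v=P_\gamma+\tau V,\qquad(\Delta_\zeta+\mathcal T)V=0,
\]
with $V$ analytic in $(s,\zeta)$ and in the triple.

On $\widetilde S$ we have $|x_n-\gamma|\le C\tau|\zeta|^{2\lambda-2}$. So $V=O(|\zeta|^{2\lambda})$ and $\nabla_\zeta V=O(|\zeta|^{2\lambda-1})$ there. The lowest nonzero term of $V$ in powers of $(\xi_1,\xi_2)$ is harmonic in $\zeta$. If its degree were less than $2\lambda$, it would have zero Cauchy data on a line, which is impossible. Thus $V$ vanishes to order $2\lambda$ along $\{\zeta=0\}$.

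For the triple $(0,x_{n-1},0)$, the Cauchy data on the slit and \eqref{eq:differential} give $V=\lambda^{-1}\operatorname{Re}\zeta^{2\lambda}$. By continuity in the triple,
\begin{equation}\label{eq:V}
V=\lambda^{-1}\operatorname{Re}\zeta^{2\lambda}+o(1)|z|^\lambda,\qquad|D_x^iV|\le C|z|^{\lambda-i}\quad(i=1,2).
\end{equation}

Let $v$ be $\tilde v$ off $K$ and $0$ on $K$. Then $v\in C^{1,1}$, and off $K$ we have $\Delta v=1$ and $\de_{nn}v\ge\frac12$. A vertical line with $B\le0$ meets $K$, so by convexity $v>0$ on it outside $K$. On a vertical line with $B>0$, consider the point where $x_n=\gamma$. There \eqref{eq:V} gives $v\ge c\tau B^\lambda$ and $|\de_nv|\le C\tau B^{\lambda-1}$. By convexity,
\[
v\ge c\tau B^\lambda-C\tau^2B^{2\lambda-2}\ge\tfrac c2\tau B^\lambda
\]
on the whole line. So $v$ is a solution, and (a) and (b) hold.

\emph{Proof of (c) when $\lambda$ is not even.} Move the triple along a segment and fix $x$. The value $v(x)$ is continuous in the parameter. Where it is positive, its derivative is at most $C(|\dot\gamma|_*+\tau|\dot B|_*+|\dot\tau|)$. This is clear for odd $\lambda$. For the cusp it holds because $(s,z)$ moves at speed at most $C(|\dot\gamma|_*+|\dot B|_*)$, while $\nabla_{s,z}V$ is bounded.
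\end{proof}

For $\tau>0$ we call $v[\gamma,B,\tau]$ a \emph{model}. Absorbing $\tau$ into $B$, we see that it is a Sakai solution. By uniqueness in the Cauchy problem, the construction commutes with orthogonal changes of $x'$. It is unchanged if $B$ is divided by $a>0$ and $\tau$ is multiplied by $a^\lambda$ (for even $\lambda$) or by $a^{\lambda-1}$ (otherwise). Moreover, for $y\in M$,
\begin{equation}\label{eq:scaling}
v[\gamma,B,\tau]_{y,r}=v\Big[\frac{\gamma(y'+r\,\cdot)-y_n}r,\ \frac{B(y'+r\,\cdot)}r,\ r^{\lambda-2}\tau\Big].
\end{equation}
By \eqref{eq:scaling} and (c), $v-P_\gamma$ vanishes to order $\lambda$ at each point of $M$. A \emph{flat sequence} is a sequence of $\kappa_j$-flat models with $\kappa_j\to0$.

\subsection{Tangent vectors}
For polynomials $\dot\gamma,\dot B$, consider the following conditions on a function $w$ that is harmonic on each side of $\Pi$. Its odd part is $w[\dot\gamma]$. On the upper side of $\Pi\cap\{x_{n-1}<0\}$, the Cauchy data $(w,\de_nw)$ of its even part are
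\begin{equation}\label{eq:tangentdata}
(x_{n-1}^{\lambda-1}\dot B,\ 0)\quad\text{if $\lambda$ is even},\qquad(0,\ -h'(x_{n-1})\dot B)\quad\text{otherwise}.
\end{equation}
There is at most one such function, and we denote it by $w[\dot\gamma,\dot B]$. For example, $w[0,1]=\de_{n-1}\psi$.

\begin{lemma}\label{lem:tangent}
Let $v_j=v[\gamma_j,B_j,\tau_j]$ be a flat sequence. Then $(v_j-P_{\gamma_j})/\tau_j\to\psi$ in $L^2(B_1)$. Suppose also that $0<\eps_j=o(\tau_j)$, and that $\dot\gamma_j\to\dot\gamma$ and $\dot B_j\to\dot B$ are polynomials of bounded degree. Then
\[
\frac{v[\gamma_j+\eps_j\dot\gamma_j,\ B_j+\eps_j\tau_j^{-1}\dot B_j,\ \tau_j]-v_j}{\eps_j}\to w[\dot\gamma,\dot B]\qquad\text{in }L^2(B_1).
\]
\end{lemma}
\begin{proof}
Both quotients are bounded, by Lemma \ref{lem:models}(c). On compact sets off $\Pi$ they are harmonic for large $j$. So they subconverge in $L^2$ to functions that are harmonic in each half ball.

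Near $-e_{n-1}/2$, a model is $P_{\gamma,\tau B^\lambda/\lambda}$ if $\lambda$ is even. Otherwise it is $P_{\gamma\pm\tau h(B)}$ on the two sides of $K$. So \eqref{eq:differential} gives the Cauchy data of the limits there, and they are those of $\psi$ and of $w[\dot\gamma,\dot B]$. Unique continuation concludes the proof.
\end{proof}

\subsection{The linearized problem}
Let $\mathcal N$ be $\emptyset$, $\Pi$ or $\Pi\cap\{x_{n-1}\le0\}$, according as $\lambda$ is even, odd or a half-integer. The linearized problem is
\begin{equation}\label{eq:linear}
w\in H^1_{\rm loc}\cap L^\infty_{\rm loc},\qquad\Delta w=0\ \text{ off }\mathcal N,\qquad w=0\ \text{ on }\mathcal N .
\end{equation}

\begin{lemma}\label{lem:linearization}
Let $v_j$ be a flat sequence, and let $u_j$ be solutions with $\|u_j-v_j\|_1\le\eps_j=o(\tau_j)$. Then $w_j:=(u_j-v_j)/\eps_j$ subconverges in $L^2_{\rm loc}(B_1)$ to a solution of \eqref{eq:linear}.
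\end{lemma}
\begin{proof}
Compactness follows from \eqref{eq:elliptic}. On a compact set disjoint from $\mathcal N\cup L$ we have $v_j\ge c\tau_j$. So $u_j>0$ and $w_j$ is harmonic there, for large $j$. If $\lambda$ is even, $L$ is removable and we are done.

Otherwise, take a compact subset of $(\mathcal N\setminus L)\cap B_1$. Over each of its points, $K_j$ contains a vertical segment of length $c\tau_j$. By \eqref{eq:elliptic}, the set $K_j\cap\{u_j>0\}$ has locally measure $O(\eps_j)=o(\tau_j)$. So, for $x'$ outside a set of measure $o(1)$, the function $w_j$ vanishes at some point $(x',o(1))$. For these $x'$,
\[
|w_j(x',0)|^2\le o(1)\int|\de_nw_j|^2\,dx_n .
\]
Since $w_j$ is locally bounded in $L^\infty$ and in $H^1$, its trace tends to zero on $\mathcal N$.
\end{proof}

We next describe the solutions of \eqref{eq:linear} in $B_1$. The odd part is harmonic. For the even part, write $x_{n-1}+ix_n=\varrho e^{i\theta}$ with $|\theta|\le\pi$, and expand
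\[
w^{\rm even}=\sum_\nu\varrho^\nu\,\omega_\nu(x'',\varrho)\,Y_\nu(\theta).
\]
Here $Y_\nu=\cos\nu\theta$ with $\nu\in\N$ if $\lambda$ is even, $Y_\nu=\sin\nu|\theta|$ with $\nu\in1+\N$ if $\lambda$ is odd, and $Y_\nu=\cos\nu\theta$ with $\nu\in\frac12+\N$ for the cusp.

The function $\omega_\nu(x'',|Z|)$ is harmonic in $(x'',Z)\in\R^{n-2}\times\R^{2\nu+2}$ for $Z\ne0$. It is $O(|Z|^{-\nu})$, so the singularity is removable. Thus $\omega_\nu$ is analytic in $(x'',\varrho^2)$. The recursion for its power series in $\varrho^2$ shows that
\begin{equation}\label{eq:axis}
\omega_\nu(\cdot,0)\equiv0\quad\Longrightarrow\quad\omega_\nu\equiv0 .
\end{equation}

Separating variables on the sphere gives $w=\sum_dw_d$, where the $w_d$ are $d$-homogeneous solutions, mutually orthogonal in every $L^2(B_r)$. For $w_d$, each $\omega_\nu$ is a homogeneous polynomial of degree $d-\nu$. In particular,
\begin{equation}\label{eq:spectrum}
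d\in\tfrac12\N .
\end{equation}

We call the modes with $\nu<\lambda-1$ \emph{unfolding}. On the slit, the Cauchy data of any other mode have the form \eqref{eq:tangentdata}, with a polynomial $\dot B$. Indeed, they contain the factor $|x_{n-1}|^\nu$ or $|x_{n-1}|^{\nu-1}$ respectively, and $\nu-(\lambda-1)\in\N$. Hence:
\begin{itemize}
\item[$(**)$] A $d$-homogeneous solution with no unfolding modes equals $w[\dot\gamma,\dot B]$, where $\dot\gamma$ and $\dot B$ are zero or homogeneous polynomials of degrees $d-1$ and $d-\lambda+1$.
\end{itemize}

\section{Accelerated decay}\label{sec:decay}

We say that $v[\gamma,B,\tau]$ is \emph{adapted} to $u$ at $y$ if $y\in M$ and $u-P_\gamma$ vanishes to order $\lambda$ at $y$. In that case $u-v$ also vanishes to order $\lambda$ at $y$.

\subsection{A weak decay estimate}
The next lemma plays the role of the Monneau-type formula in \cite{FrS}.

\begin{lemma}\label{lem:weak}
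Let $v$ be a $\kappa_0$-flat model adapted to $u$ at $0$, with $\|u-v\|_1\le\kappa_0$. Then
\[
\|u-v\|_r\le Cr^{\lambda-\frac14+\frac n2}\|u-v\|_1\qquad\text{for }r\le1 .
\]
\end{lemma}
\begin{proof}
Suppose not, and take counterexamples $u_j,v_j$ with $\kappa_0$ replaced by $1/j$ and $C$ by $j$. The function $r^{-(\lambda-1/4+n/2)}\|u_j-v_j\|_r$ tends to $0$ with $r$. So it has a maximum point $r_j$, and necessarily $r_j\to0$.

Rescale by $r_j$ and keep the notation. We get a flat sequence, and $\eps_j:=\|u_j-v_j\|_1\to0$ by Lemma \ref{lem:freq}(b). The functions $(u_j-v_j)/\eps_j$ converge in $L^2_{\rm loc}(\R^n)$ to some $w$ with
\begin{equation}\label{eq:growth}
\|w\|_1=1,\qquad\|w\|_R\le R^{\lambda-\frac14+\frac n2}\quad\text{for all }R>0 .
\end{equation}

If $\eps_j/\tau_j\to0$, then $w$ solves \eqref{eq:linear} in $\R^n$. By \eqref{eq:growth}, it can only have a component of degree $\lambda-\frac14$. This contradicts \eqref{eq:spectrum}.

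Otherwise $\tau_j/\eps_j\to\beta<\infty$. By Lemmas \ref{lem:signorini} and \ref{lem:tangent}, $(u_j-P_{\gamma_j})/\eps_j$ tends to the Signorini solution $q=w+\beta\psi$. We have $\|q\|_R\le CR^{\lambda+n/2}$, for $R\ge1$ by \eqref{eq:growth} and for $R\le1$ by Lemma \ref{lem:freq}(b). By (S1), $q$ is $\lambda$-homogeneous, and hence so is $w$. This contradicts \eqref{eq:growth} as $R\to\infty$.
\end{proof}

\subsection{Nearby singular points}

\begin{lemma}\label{lem:nearby}
In the setting of Lemma \ref{lem:linearization}, let $w_j\to w$, and let $y_j\to y$ be $(\lambda,o(1))$-points of $u_j$. Then $y\in L$, and the coefficients of $w$ satisfy
\[
\omega_\nu(y'',0)=0\qquad\text{for all }\nu<\lambda-1 .
\]
Moreover, along a subsequence, $\dist(y_j,M_j)=O(\eps_j/\tau_j)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:tangent}, $(u_j-P_{\gamma_j})/\tau_j\to\psi$. Lemma \ref{lem:spine} shows that $\psi$ vanishes to order $\lambda$ at $y$, so $y\in L$. It also gives polynomials $\pi_j$ of degree less than $\lambda-1$, with $|\pi_j|_*=o(\tau_j)$. Put $t_j:=B_j(y_j')\to0$. The model
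\[
\tilde v_j:=v[\gamma_j+\pi_j,\ B_j-t_j,\ \tau_j]
\]
is adapted to $u_j$ at $y_j$.

Let $D_j:=\eps_j+|\pi_j|_*+\tau_j|t_j|=o(\tau_j)$. By Lemma \ref{lem:tangent},
\[
\frac{u_j-\tilde v_j}{D_j}\to\alpha w-w[\pi]+t\,\de_{n-1}\psi,\qquad\alpha+|\pi|_*+|t|=1,
\]
where $\alpha=\lim\eps_j/D_j$. Apply Lemma \ref{lem:weak} in $B_{1/2}(y_j)$. It shows that this limit vanishes to order $\lambda-\frac14$ at $y$.

Now $w[\pi]$ is an odd polynomial of degree at most $\lambda-\frac12$. The function $\de_{n-1}\psi$ is even, and homogeneous of degree $\lambda-1$ about $y$. So $\alpha=0$ would force $\pi=0$ and $t=0$, which is impossible. Hence $D_j=O(\eps_j)$, and this bounds $\dist(y_j,M_j)$.

Finally, $w[\pi]$ and $\de_{n-1}\psi$ have no unfolding modes. So each unfolding mode $\varrho^\nu\omega_\nu Y_\nu$ of $w$ vanishes at $y$ to order $\lambda-\frac14>\nu$. This means that $\omega_\nu(y'',0)=0$.
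\end{proof}

Arguing by contradiction, we obtain a quantitative form of the last assertion. If $v$ is $\kappa_0$-flat, $\|u-v\|_1\le\kappa_0\tau$, and $y$ is a $(\lambda,\kappa_0)$-point of a solution $u$, then
\begin{equation}\label{eq:edge}
\dist(y,M)\le C\|u-v\|_1/\tau .
\end{equation}

\subsection{Improvement at a rich scale}
Fix $s\in(n-3,n-2)$.

\begin{proposition}\label{prop:improve}
For every $\eta>0$ there are $\kappa_\eta,C_\eta>0$ such that the following holds. Let $v=v[\gamma,B,\tau]$ be $\kappa_\eta$-flat and adapted to $u$ at $0$, with $\eps:=\|u-v\|_1\le\kappa_\eta\tau$. Assume that the set of $(\lambda,\kappa_\eta)$-points of $u$ has $\HH^s_\infty$ content at least $c_0$. Then there are polynomials $\dot\gamma,\dot B$, with degrees and coefficients bounded by $C_\eta$, such that
\[
\tilde v:=v[\gamma+\eps\dot\gamma,\ B+\eps\tau^{-1}\dot B,\ \tau]
\]
is adapted to $u$ at $0$, and $\|u-\tilde v\|_{1/2}\le\eta\eps$.
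\end{proposition}
\begin{proof}
Choose $k$ with $2^{-k}\le\eta/2$. Consider the sums of homogeneous solutions of \eqref{eq:linear} with degrees in $[\lambda,k]$ and with no unfolding modes. They form a space of finite dimension. Choose $C_\eta$ to bound the polynomials given by $(**)$ on the unit ball of this space for the norm $\|\cdot\|_1$.

Suppose that the statement fails along a sequence with $\kappa_\eta$ replaced by $1/j$. Then $\eps_j>0$. Let $w=\lim(u_j-v_j)/\eps_j$, so that $\|w\|_1\le1$. The $(\lambda,1/j)$-points accumulate on a set $Z$ with $\HH^s(Z)>0$.

By Lemma \ref{lem:nearby}, $Z\subset L$, and $\omega_\nu(\cdot,0)$ vanishes on $Z$ for $\nu<\lambda-1$. These functions are analytic on a ball of $\R^{n-2}$, and $s>n-3$. So they vanish identically. By \eqref{eq:axis}, $w$ has no unfolding modes, and neither do its components $w_d$. By Lemma \ref{lem:weak} and \eqref{eq:spectrum}, $w_d=0$ for $d<\lambda$.

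Thus $\sum_{d\le k}w_d=w[\dot\gamma,\dot B]$, where $\dot\gamma=O(|x'|^{\lambda-1})$ and $\dot B(0)=0$. The corresponding models $\tilde v_j$ are adapted at $0$. By Lemma \ref{lem:tangent},
\[
\frac{\|u_j-\tilde v_j\|_{1/2}}{\eps_j}\to\Big\|\sum_{d>k}w_d\Big\|_{1/2}\le2^{-k}<\eta .
\]
This is a contradiction.
\end{proof}

\subsection{The iteration}
Let $E:=\{x\in\KK:\lambda(x)=\lambda\}$. Rich scales always refer to $E$ and $s$.

A \emph{$\kappa$-approximation at $(x,r)$} is a model adapted to $u_{x,r}$ at $0$ whose triple, after an orthogonal change of $x'$, satisfies
\[
\nabla B(0)=e_{n-1},\qquad\sup_\BB\,(|D^2\gamma|+|D^2B|)\le\kappa,\qquad r^\lambda\le\tau\le\kappa .
\]
Since $\lambda>2$, adaptedness gives $\nabla\gamma(0)=0$. So the model is $C\kappa$-flat. Its \emph{error} is $\|u_{x,r}-v\|_1/\tau$. Fix $\kappa_1$ much smaller than $\kappa_0$, and put $C_*:=2^{\lambda+n/2}$. We record three facts.

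\begin{itemize}
\item[(A)] A $\kappa$-approximation at $(x,r)$ with error $a$ rescales to a $\kappa/2$-approximation at $(x,r/2)$ with error at most $C_*a$.
\item[(B)] For each $\eta>0$ there are $\kappa\le\kappa_1$ and $\delta,\bar r>0$ with the following property. Let $x\in E$, and let $r\le\bar r$ be rich for $x$. Then a $\kappa$-approximation at $(x,r)$ with error $a\le\delta$ yields a $\kappa$-approximation at $(x,r/2)$ with error at most $\eta a$.
\item[(C)] Given $x\in E$ and $\kappa,\delta>0$, at every sufficiently small rich scale $r$ there is a $\kappa$-approximation at $(x,r)$ with error less than $\delta$.
\end{itemize}

Fact (A) follows from \eqref{eq:scaling}.

For (B), use $(*)$ and apply Proposition \ref{prop:improve} with $\eta/(2C_*)$ in place of $\eta$. Then rescale by $1/2$. The second derivatives of the new data are at most $(\kappa+C\delta)/2$, where $C$ depends on $\eta$. Restoring the normalization of $\nabla B(0)$ changes $B$ and $\tau$ by factors $1+O(a)$. So it suffices to take first $\kappa$ small and then $\delta$ much smaller.

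For (C), take rich scales $r_j\to0$, and let $q$ be a blow-up given by Proposition \ref{prop:blowup}. By $(*)$, Lemma \ref{lem:spine} and (S2), $q$ is invariant along a set of directions of positive $\HH^s$ measure. These span at least $n-2$ dimensions. By (S3), $q=\psi/\|\psi\|_1$ in suitable coordinates. By Lemma \ref{lem:tangent}, the models $v[\gamma^{r_j},x_{n-1},\tau_{r_j}/\|\psi\|_1]$ have errors tending to zero. They are $\kappa$-approximations for large $j$.

\begin{proposition}\label{prop:decay}
Let $E^*$ be the set of points of $E$ that satisfy \eqref{eq:rich}, for a given $\vartheta>0$. Then \eqref{eq:expansion} holds at every point of $E^*$ and for every $N$. Moreover, $E^*$ is covered by countably many $C^\infty$ manifolds of dimension $n-2$.
\end{proposition}
\begin{proof}
\textbf{Step 1: decay.} Fix $x\in E^*$ and $N\ge4$. Choose $\eta<1$ with $C_*\eta^\vartheta\le2^{-N-1}$, and let $\kappa,\delta,\bar r$ be given by (B). Let $\ell_1$ be so large that (B) and (C) apply at the rich scales below $2^{-\ell_1}$.

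Starting from the first such scale, we carry a $\kappa$-approximation down the scales $2^{-\ell}$. At a scale that is not rich we use (A). At a rich scale, if we have no approximation with error less than $\delta$, we take one from (C), and in any case we then use (B).

Let $a_\ell$ be the minimum of $\delta$ and the error on arrival at the scale $2^{-\ell}$, with $a_\ell=\delta$ before the start. Then $a_{\ell+1}\le C_*a_\ell$ always, and $a_{\ell+1}\le\eta a_\ell$ at rich scales with $\ell\ge\ell_1$. By \eqref{eq:rich},
\begin{equation}\label{eq:decay}
a_\ell\le C_*^\ell\,\eta^{\vartheta\ell-\ell_1}\le2^{-N\ell}<\delta
\end{equation}
for all $\ell$ beyond a threshold. The threshold depends on $x$ only through $\ell_0$ and $\ell_1$.

\smallskip\noindent\textbf{Step 2: the expansion.} Beyond the threshold, (C) is no longer used. Undo the rescalings and the normalizations. Since $\sum a_\ell<\infty$, the normalizing factors converge to a positive limit. We obtain triples $(\gamma_\ell,B_\ell,\tau)$ in the original coordinates, with a fixed $\tau$. Consecutive triples differ by polynomials of bounded degree, whose coefficients of degree $d$ are $O(2^{-\ell(N+1-d)})$.

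Add to the first triple all the increments of degree $d\le N/2$. These series converge, and the result defines a Sakai solution $v$ near $x$. At the scale $r=2^{-\ell}$, its rescaled data differ from those of the $\ell$-th approximation by at most
\[
C\sum_{i\ge\ell}2^{-Ni}2^{(i-\ell)(N/2-1)}+C\sum_{i<\ell}2^{-Ni}2^{-(\ell-i)(N/2-1)}\le Cr^{N/2-1}.
\]
By Lemma \ref{lem:models}(c), \eqref{eq:decay} and \eqref{eq:elliptic}, $u-v=O(|y-x|^{N/2})$. As $N$ is arbitrary, \eqref{eq:expansion} follows.

\smallskip\noindent\textbf{Step 3: uniformity.} Let $F_j$ be the set of $x\in E^*$ such that $\ell_0(x)\le j$ and such that, for every dyadic $r\le1/j$, there is a $\kappa_1$-approximation at $(x,r)$ with error at most $r$. By Step 1, $E^*=\bigcup_jF_j$.

Given $\kappa$ and $\delta$, choose $i$ with $2^{-i}\kappa_1\le\kappa$ and apply (A) $i$ times. For $x\in F_j$ this gives a $\kappa$-approximation at every small dyadic scale $r$, with error at most $(2C_*)^ir$. So (C) holds uniformly on $F_j$. Hence \eqref{eq:decay} is uniform on $F_j$, for each $N$.

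For $x\in F_j$ and small dyadic $r$, choose a $\kappa_1$-approximation $v^{x,r}$ whose error is within $e^{-1/r}$ of the infimum. Its error is at most $C_Nr^N$ for every $N$, with $C_N$ independent of $x$ and $r$.

\smallskip\noindent\textbf{Step 4: the covering.} Let $M_{x,r}$ be the edge of $v^{x,r}$, in the original coordinates. Take $y\in F_j\cap B_{r/16}(x)$ and $r'\in\{r,r/2\}$. Rescale $B_{r/4}(x)$ to the unit ball. There $v^{x,r}$ becomes a $C\kappa_1$-flat model $v$ with $\tau\ge cr^\lambda$, and $v^{y,r'}$ becomes a solution $\tilde u$. Both approximate $u$, so
\[
\|\tilde u-v\|_1\le C_Nr^N\le C_Nr^{N-\lambda}\tau .
\]
For small $r$, the vertical directions at $x$ and $y$ are close. Hence the points of the edge of $\tilde u$ in $B_{1/2}$ are $(\lambda,\kappa_0)$-points of $\tilde u$. Applying \eqref{eq:edge} to $\tilde u$ and $v$ gives \eqref{eq:compatible}. Lemma \ref{lem:whitney} now covers $F_j$.
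\end{proof}

\section{The lower strata}\label{sec:lower}

Fix $1\le m\le n-2$, a compact set $E\subset\Sigma_m$, and $s\in(m-1,m)$. At $x\in E$ choose coordinates in which $p_x$ is diagonal, with kernel $L_m:=\R^m\times\{0\}$. The positive eigenvalues of $p_x$ are bounded below on $E$. We follow Section \ref{sec:decay}, which simplifies because $L_m$ has zero capacity.

\subsection{Models and weak decay}
The models are now
\[
v=P_{\gamma,f},\qquad f=\tfrac12\sum_{i=1}^{n-1-m}B_i^2,\qquad|\gamma|_*\le\kappa_0,
\]
where $B=(B_i)$ is a vector of data. Such a $v$ is a \emph{$\kappa$-approximation at $(x,r)$} if
\[
\gamma(0)=0,\quad B(0)=0,\qquad\sup_\BB\,(|D^2\gamma|+|D^2B|)\le\kappa,\qquad|D^2v(0)-D^2p_x|\le\kappa .
\]
Its \emph{error} is $\|u_{x,r}-v\|_1$.

For small $\kappa$ these conditions give $|\gamma|_*\le C\kappa$. They also give that $B$ is $C\kappa$-close to a linear map $B^0$ with $|B^0|^2/2=p_x(\cdot,0)$. So $v$ is $C\kappa$-close to $p_x$ in $C^2(Q)$. The set $M:=\{x_n=\gamma,\ B=0\}$ is an analytic graph over $L_m$, and convexity in $x_n$ gives
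\begin{equation}\label{eq:nondeg}
v\ge c\dist(\cdot,M)^2 .
\end{equation}
In particular, $v$ is a solution with contact set $M$.

Let $p$ be one of the forms $p_x$, $x\in E$, or a limit of them. If two sequences of solutions converge to $p$, then any $L^2_{\rm loc}$ limit of their normalized differences is locally bounded, and harmonic off $L_m$. So it is harmonic.

\begin{lemma}\label{lem:weaklower}
Let $u,v$ be solutions in $B_1$ with $|u_{0,r}-p|+|v_{0,r}-p|\le\kappa_0$ in $B_1$ for all $r\le1$. Then $\|u-v\|_r\le Cr^{7/4+n/2}\|u-v\|_1$ for $r\le1$.
\end{lemma}
\begin{proof}
Argue as in Lemma \ref{lem:weak}, using $u-v=O(|x|^2)$. After rescaling at the maximum point, both sequences converge to the same form $p$. So we get a nonzero entire harmonic function with $\|w\|_R\le R^{7/4+n/2}$ for all $R>0$. There is no such function.
\end{proof}

\subsection{Decay and covering}

\begin{proposition}\label{prop:lower}
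Let $E^*$ be the set of points of $E$ that satisfy \eqref{eq:rich}, for a given $\vartheta>0$. At every point of $E^*$ and for every $N$, \eqref{eq:expansion} holds with a model of this section. Moreover, $E^*$ is covered by countably many $C^\infty$ manifolds of dimension $m$.
\end{proposition}
\begin{proof}
Fact (A) holds with $C_*=2^{2+n/2}$ and with $\kappa$ in place of $\kappa/2$. Fact (C) holds uniformly on $E$, with $v=p_x$, by \eqref{eq:caff}.

To prove (B), we first establish the analogue of Proposition \ref{prop:improve}. Consider $u_j=u_{x_j,r_j}$ at rich scales $r_j\to0$, with $p_{x_j}\to p$. Let $v_j$ be $o(1)$-approximations with errors $0<\eps_j\to0$. Then $(u_j-v_j)/\eps_j$ tends to a harmonic function $w$, with $\|w\|_1\le1$. By \eqref{eq:caff} and Lemma \ref{lem:weaklower}, $w$ has no terms of degree $0$ or $1$.

Let $y_j\in B_{1/2}$ be rescaled points of $E$, with $y_j\to y$. Then $y\in L_m$. Let $y_j-t_j$ be the point of $M_j$ nearest to $y_j$. The solution $\tilde v_j:=v_j(\cdot-t_j)$ vanishes at $y_j$ together with its gradient, and
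\[
\frac{u_j-\tilde v_j}{\eps_j+|t_j|}\to\alpha w+t\cdot\nabla p,\qquad t\perp L_m,\quad\alpha+|t|=1 .
\]
By \eqref{eq:caff} and the continuity of $p_x$, Lemma \ref{lem:weaklower} applies in $B_{1/2}(y_j)$. So the limit vanishes to order $7/4$ at $y$. The linear function $t\cdot\nabla p$ vanishes on $L_m$, and it is nonzero if $t\ne0$. Hence $\alpha>0$ and $w(y)=0$.

Such points $y$ form a set of positive $\HH^s$ measure, and $s>m-1$. So $w\equiv0$ on $L_m$.

The components of $B^0$ generate the ideal of polynomials in $x'$ that vanish on $L_m$. So for each $k$, the Taylor polynomial of $w$ of degree $k$ has Cauchy data
\[
\big(B^0\cdot\dot B,\ -(\de_{nn}p)\,\dot\gamma\big)
\]
on $\Pi$, where $\dot\gamma,\dot B$ are polynomials that vanish at $0$ and are bounded in terms of $k$. By \eqref{eq:differential}, the models with data $(\gamma_j+\eps_j\dot\gamma,\ B_j+\eps_j\dot B)$ are within $(2^{-k}+o(1))\eps_j$ of $u_j$ in $L^2(B_{1/2})$. This is the required improvement.

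After rescaling by $1/2$, the second derivatives of the new data are at most $(\kappa+C\delta)/2$. Call the new model $\tilde v$. Since $\tilde v-p_x$ is harmonic,
\[
|D^2\tilde v(0)-D^2p_x|\le C\big(\|\tilde v-u_{x,r}\|_{1/2}+\|u_{x,r}-p_x\|_{1/2}\big)\le\kappa
\]
if $\delta$ and $\bar r$ are small. This proves (B).

Steps 1 and 2 of the proof of Proposition \ref{prop:decay} now apply without change. The decay is uniform on each set $\{\ell_0\le j\}$, and we choose $v^{x,r}$ as in Step 3. For Step 4, two of these approximations differ by at most $C_Nr^N$ in $B_{r/8}(x)$, by \eqref{eq:elliptic}. So \eqref{eq:nondeg} gives \eqref{eq:compatible}, and Lemma \ref{lem:whitney} applies.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Since $x\mapsto p_x$ is continuous and $\Sigma$ is relatively closed, each stratum is a countable union of compact sets.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
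Let $E\subset\Sigma_m$ be compact. For each pair of rationals $m-1<s<s'<m$, apply Lemma \ref{lem:rich} and Proposition \ref{prop:lower}. The union of the resulting sets $E^*$ has the required properties. Its complement in $E$ is $\HH^{s'}$-null for every $s'>m-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The strata $\Sigma_m$ with $m\le n-3$ have dimension at most $n-3$. The stratum $\Sigma_{n-2}$ is handled by Theorem \ref{thm:lower}, whose models are then Sakai solutions of kind (i) with $\lambda=2$.

In $\Sigma_{n-1}\setminus\Sigma^\infty$, Corollary \ref{cor:other} allows us to discard the points whose order is not in $\II$. For each $\lambda\in\II$, each $\KK$ in a countable compact exhaustion, and each pair of rationals $n-3<s<s'<n-2$, apply Lemma \ref{lem:rich} and Proposition \ref{prop:decay}. The points that belong to none of the resulting sets $E^*$ form a set of dimension at most $n-3$. Let $S$ be the union of all the discarded sets.
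\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3d}]
By Theorem \ref{thm:main}, it only remains to cover $\Sigma^\infty$ by $C^\infty$ surfaces. This is due to \cite{FZ}, and it also follows from the lemmas above.

For $x\in\Sigma^\infty\cap\KK$, let $M_{x,r}$ be the graph of the polynomial of Lemma \ref{lem:jets}, with an exponent $\mu(r)$ that tends to infinity slowly enough as $r\to0$. The corresponding squares are within $C_Nr^N$ of $u$ in $B_r(x)$, for every $N$. A square grows quadratically away from its contact set, so \eqref{eq:compatible} holds. Lemma \ref{lem:whitney} concludes the proof.
\end{proof}

\end{document}
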